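\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\title[The Alexander--Orbach conjecture in dimension six]{On the Alexander--Orbach conjecture for the metric graph free field in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the incipient infinite cluster of the Gaussian free field on the metric graph of $\Z^6$. The chemical distance and the effective resistance from the origin to Euclidean distance $r$ are $r^2(\log r)^{-1/4+o(1)}$ and $r^2(\log r)^{-1/3+o(1)}$. Random walk on the cluster has return probability $t^{-2/3}(\log t)^{-1/18+o(1)}$. Thus the Alexander--Orbach conjecture holds in the upper critical dimension, with an explicit logarithmic correction.
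\end{abstract}

\section{Introduction}

Place a random walker on a critical percolation cluster of $\Z^d$ conditioned to be infinite. Alexander and Orbach \cite{AO} predicted that the walker is at its starting point at time $t$ with probability about $t^{-2/3}$. This is the right answer on a critical tree, and it is expected on $\Z^d$ when long cycles can be ignored, that is, when $d>6$. In dimension six, cycles should occur on a sparse but infinite set of scales, and each of them lowers the resistance. Does the exponent $2/3$ survive, and what is the total effect of these cycles?

We answer this question for the sign clusters of the Gaussian free field $\phi$ on the metric graph $\Gamma$ of $\Z^6$, in which every edge is a line segment. A \emph{cluster} is a connected component of $\{\phi\neq0\}$. Lupu \cite{Lu} showed that this model is critical. We regard a connected subset of $\Gamma$ as a graph, made of the vertices and the whole edges that it contains. Write $\C_x$ for the cluster of $x$, and $B_r=\{x\in\Z^6:|x|\leq r\}$.

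Let $\theta(r)$ be the probability that $\C_0$ contains a vertex outside $B_r$. Cai and Ding \cite{CD} proved that $\theta(r)=r^{-2+o(1)}$ and conjectured a logarithmic correction. Rodriguez, Shi and Zhang \cite{RSZ} reduced the error to a logarithmic factor, and Gao \cite{Ga} proved that
\begin{equation}\label{arm}
\theta(r)\asymp r^{-2}(\log r)^{1/2}.
\end{equation}
We use the upper bound in (\ref{arm}). The \emph{incipient infinite cluster} $\I$ is the limit in law of $\C_0$ conditioned on $x\in\C_0$, as $|x|\to\infty$; see Werner \cite{We}.

Give each edge of $\I$ unit length and unit resistance. Consider simple random walk on $\I$, with jump rate one, started at $0$. Given $\I$, let $q_t$ be its probability of being at $0$ at time $t$, and let $\mathcal T_r$ be its mean exit time from $B_r$. We write $Z_r\approx f(r)$ if $\log(Z_r/f(r))/\log\log r\to0$ in probability as $r\to\infty$.

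\begin{theorem}\label{main}
The incipient infinite cluster in dimension six has the following properties.
\begin{enumerate}
\item[\rm(i)] The graph distance from $0$ to $\I\setminus B_r$ is $\approx r^2(\log r)^{-1/4}$. The number of vertices within graph distance $r$ of $0$ is $\approx r^2$.
\item[\rm(ii)] The effective resistance between $0$ and $\I\setminus B_r$ is $\approx r^2(\log r)^{-1/3}$.
\item[\rm(iii)] We have $q_t\approx t^{-2/3}(\log t)^{-1/18}$ and $\mathcal T_r\approx r^6(\log r)^{-5/6}$.
\end{enumerate}
\end{theorem}

The Alexander--Orbach conjecture was proved for Bernoulli percolation in high dimensions by Kozma and Nachmias \cite{KN}. For the present model it was proved for $d>20$ by Ganguly and Nam \cite{GN}, and Ganguly and Jing \cite{GJ} obtained sharp intrinsic estimates for all $d>6$. In dimension six we know of no earlier determination of the spectral dimension, or of any logarithmic exponent in Theorem \ref{main}. The closest results at a critical dimension concern the four-dimensional uniform spanning tree \cite{HH} and random walk trace \cite{Sh}.

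Our method has a parallel in the study by Le Gall and Merle \cite{LGM} of super-Brownian motion in its critical dimension. They expand moments of the occupation measure at a branch point, observe that all intermediate scales contribute equally, discard the extreme scales, and obtain exact constants by summing over the others. We use a similar summation over scales twice. The first application is to the Newtonian potential of a cluster at one of its points. Here the branching rate is not given in advance. It is the reciprocal of the potential, so the sum over scales becomes an equation for it. The second application is to cycles. Along a path of length $n$, a cycle with sides of lengths $\tau$ and $\tau'$ comparable to $n$ turns out to occur at rate $(\tau+\tau')^{-3}d\tau\,d\tau'/\log n$ per step. The exponents in (i) and (ii) are then the integrals
\begin{equation}\label{integrals}
\int_0^\infty\frac{(1-y)_+}{(1+y)^3}\,dy=\frac14,\qquad
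\int_0^\infty\frac1{1+y}\,\frac{dy}{(1+y)^3}=\frac13 .
\end{equation}

Several ingredients have a history. Playing an escape probability against a Green function sum is Lawler's device \cite{La}. A self-consistent equation producing $(\log r)^{1/2}$ appears in Hutchcroft's work on long-range percolation \cite{Hu}. The description of a conditioned cluster by an added Brownian path is developed in \cite{We}, and the passage from volume and resistance to $q_t$ is classical \cite{KM}. Finally, (\ref{integrals}) is a rigorous counterpart of the one-loop computations made by physicists for Bernoulli percolation \cite{HKL,SJ}, where the exponents are different. We expect that the factors $(\log r)^{o(1)}$ in Theorem \ref{main} can be replaced by tight ones, but we do not prove this.

\section{Preliminary remarks}

We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$, and $\la x\ra=1+|x|$. For functions on $\Z^6$, $f(F)$ means $\sum_xf(x)F(x)$. Let $p_k$ be the transition function of simple random walk, $G=\sum_kp_k$ and $G_\delta=\sum_{k\leq\delta}p_k$. We write $Gf$ for $G*f$. With $c_0=27/\pi^3$,
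$$G(x)=\frac{3}{\pi^3|x|^4}+O(|x|^{-6}),\quad G*G(x)\sim\frac9{\pi^3|x|^2},\quad p_k(0)\sim\frac{2c_0}{k^3}\ \ (k\text{ even}).$$
We freely use the local limit theorem, the bound $p_k(x)\lesssim k^{-3}e^{-c|x|^2/k}$ (see \cite{LL}), and elementary bounds on convolutions of powers of $\la x\ra$.

Normalize $\phi$ to have covariance $G$ on $\Z^6$. By \cite{Lu}, $\phi^2/2$ is the occupation field of a Poisson soup of Brownian loops on $\Gamma$. The clusters are those of the soup, they are bounded, and given $|\phi|$ their signs are independent and uniform. The loops contained in an open set give the field with zero boundary condition on that set. Increasing functionals of the soup satisfy the FKG inequality. The strong Markov property \cite{Lu,LW} says that, given $\C_x$ and the field on it, the remaining field has zero boundary condition on $\C_x$. It has the following consequence.
\begin{enumerate}
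\item[(M)] Given one cluster and the field on it, an increasing functional of the other clusters is stochastically smaller than the same functional of the whole soup.
\end{enumerate}

Put $\nu[F]=\E\sum_\C F(\C)$, the sum being over clusters that contain a vertex. To such a cluster we attach the functions on $\Z^6$
$$m(x)=|\phi_x|\one_{\{x\in\C\}},\qquad \bar m(x)=m(x)+\one_{\{x\in\C\}},$$
and the indicator $\chi(x)$ that $\C$ contains a vertex within distance $1$ of $x$. Then $\nu[m(x)m(y)]=G(x-y)$, and $\nu[\bar m(x)\bar m(y)]\lesssim G(x-y)$. If $F$ is invariant under joint translations, and $|\C|$ denotes the number of vertices,
\begin{equation}\label{mtp}
\nu\Big[\sum_yF(\C,0,y)\Big]=\E\Big[|\C_0|^{-1}\sum_{x,y}F(\C_0,x,y)\Big].
\end{equation}

Now run an independent Brownian motion on $\Gamma$. Its successive distinct vertices form a simple random walk $(X_j)$. Before leaving $X_j$ for $X_{j+1}$, it covers a small set $\xi_j$ around $X_j$ and spends a standard exponential local time $l_j$ at $X_j$. The pairs $(\xi_j-X_j,l_j)$ are i.i.d.\ and independent of $X$. We also use the two-sided version, which is invariant under time reversal. For an integer interval $I$, let $\gamma_I$ be the union of the $\xi_j$, $j\in I$, and of the edges crossed during $I$. Let $K_I$ be the union of $\gamma_I$ and of the clusters that meet it.

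A connected set $\C$ containing a vertex meets $\gamma_I$ if and only if it meets some $\xi_j$ with $j\in I$. We then call $j$ a \emph{contact} of $\C$; this forces $\chi(X_j)=1$. For fixed $\C$ set
$$h(x)=P_x(\text{there is a contact}),\qquad e^\delta(x)=P_x(0\text{ is a contact and }1,\dots,\delta\text{ are not}),$$
and $e=e^\infty$. Last-exit decompositions give
\begin{equation}\label{last}
h=Ge,\qquad h=1\text{ on }\C\cap\Z^6,\qquad G_\delta e^\delta\leq1,\qquad e\leq e^\delta\leq\chi.
\end{equation}

The isomorphism theorem of Brydges--Fr\"ohlich--Spencer and Dynkin (Theorem 8.1.3 in \cite{MR}) states that weighting the law of $\phi^2$ by $\phi_x\phi_y$ adds twice the local time of an independent path from $x$ to $y$. Since the signs of clusters are independent, it takes the form
\begin{equation}\label{dyn}
\nu[m(x)m(y)F(\C,m)]=\sum_{k\geq0}\E_x\big[\one_{\{X_k=y\}}F(K_{[0,k]},m')\big],
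\end{equation}
where $m'(z)^2=\phi_z^2+2\sum_{j\leq k}l_j\one_{\{X_j=z\}}$ on $K_{[0,k]}$. (The last sojourn is truncated, but by lack of memory it has the law of a full one.) Replacing $m(x)m(y)$ by $\bar m(x)\bar m(y)$ inserts a weight at most $(1+l_0^{-1/2})(1+l_k^{-1/2})$. For $k\geq1$ this only costs a constant when $F$ is bounded by a quantity not involving the first and last sojourns.

The law of $\I$ is that of $K_{[0,\infty)}$ reweighted by a multiple of $1/m'(0)$; this is the description in \cite{We}, rewritten through (\ref{dyn}). By absolute continuity, it suffices to prove Theorem \ref{main} for $K_{[0,\infty)}$.

Three functions play a central role:
$$g(w)=\nu[m(0)e(w)],\qquad u(z)=\nu[m(0)h(z)]=Gg(z),\qquad S(r)=\sum_{z\in B_r}G(z)u(z).$$

\begin{lemma}\label{basic}
\begin{enumerate}
\item[\rm(i)] We have $g\lesssim G\lesssim u\lesssim\la\cdot\ra^{-2}$, and $|u(z)-u(z')|\lesssim\la z\ra^{-3}$ for neighbours $z,z'$. Moreover $\nu[\chi(x)h(y)]\lesssim u(x-y)$.
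\item[\rm(ii)] $\nu[m(x)m(y)h(w)]\lesssim\sum_vG(x-v)G(v-y)u(v-w)$.
\item[\rm(iii)] If $d_\C$ is the graph distance in $\C$, then for $F\geq0$ and $D\geq1$,
$$\nu[\bar m(x)\bar m(y)\bar m(F)\one_{\{d_\C(x,y)>D\}}]\lesssim\|GF\|_\infty/D.$$
\item[\rm(iv)] Let $\mu$ be a measure on clusters, and let $U$ be the $\mu$-mass of those having a contact before the walk leaves a set $A$. Then $EU^k\leq k!\,(13\sup_y\mu[h(y)])^k$, where $y$ ranges within distance $1$ of $A$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} The first assertions of (i) follow from (\ref{last}) and $u=Gg$. The last one follows from the FKG inequality, neighbouring values of the superharmonic function $u$ being comparable.

For (ii) use (\ref{dyn}). If a second walk, started at $w$, has a contact with $K_{[0,k]}$, then for some $j$ it visits a vertex within distance $1$ of $X_j$, or has a contact with the cluster of such a vertex. Given $X$, this has probability $\lesssim\sum_{j\leq k}u(X_j-w)$.

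In (iii), only $k>D$ contributes to (\ref{dyn}). Given $X$, the weighted mean of $\bar m(F)$ is $\lesssim\sum_{j\leq k}GF(X_j)$, and $\sum_{k>D}(k+1)k^{-3}\lesssim1/D$.

For (iv), order $k$ clusters by their first contacts and integrate them out, starting from the last. Given the past up to time $j$, a contact at a time $\geq j$ has probability at most $\sum_{|y-X_j|\leq1}h(y)$. \hfill$\square$

\smallskip
We treat distance and resistance together. The letter $R$ denotes either one, and we set
$$\begin{array}{lll}
\Delta(v,w)=(v-w)_+,&\alpha=1/4,&\text{for the distance},\\
\Delta(v,w)=v^2/(v+w),&\alpha=1/3,&\text{for the resistance}.
\end{array}$$
Thus $\Delta(v,w)$ is the gain from putting $w$ in parallel with $v$. It is homogeneous, $1$-Lipschitz in each variable, and at most $v$. Let $R(j,k)$ be the value of $R$ between $X_j$ and $X_k$ in $K_{[j,k]}$. It is subadditive and at most $k-j$. Put
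$$\rho(n)=\E[R(0,n)]/n.$$

Consider a finite network with two terminals $x,y$, and let $R_0=R(x,y)$. Its \emph{potential} $V$ is $\min(R(x,\cdot),R_0)$ in the case of the distance. In the case of the resistance it is the voltage with $V(x)=0$ and $V(y)=R_0$. In both cases $|V(z)-V(z')|\leq R(z,z')$. In the second case a unit current crosses each level, so the Dirichlet energy of $\Phi\circ V$ is at most $\int_0^{R_0}\Phi'(v)^2dv$.

\begin{lemma}\label{collapse}
Attach finitely many further networks $\C_i$ along vertex sets $A_i\cup A_i'$, on which $V$ has oscillation at most $v_i$. Then $R(x,y)$ decreases by at most $\sum_ic_i$. For each $i$ we may take $c_i=v_i$, even if $\C_i$ is a short circuit. We may also take $c_i=2d_i+\Delta(v_i,w_i)$, provided $V$ has oscillation at most $d_i$ on each of $A_i,A_i'$ and $R_{\C_i}(A_i,A_i')\geq w_i$.
\end{lemma}

\noindent{\bf Proof.} Let $J_i$ be the convex hull of $V(A_i\cup A_i')$. Put $a_i=1$ in the first alternative and $a_i=\Delta(v_i,w_i)/v_i$ in the second. Let $\Phi'=0$ on the convex hulls of $V(A_i)$ and $V(A_i')$, and $\Phi'(v)=1-\max\{a_i:v\in J_i\}$ elsewhere, with $\max\emptyset=0$. Then $W=\Phi\circ V$ is constant on $A_i$ and on $A_i'$, and the two constants differ by at most $(1-a_i)v_i$. Extend $W$ optimally to each $\C_i$.

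For the distance, $W$ is $1$-Lipschitz and $W(y)-W(x)\geq R_0-\sum c_i$. For the resistance, Dirichlet's principle bounds the new value below by $2(W(y)-W(x))$ minus the energy of $W$. Since $2\Phi'-\Phi'^2=1-(1-\Phi')^2$, an index of the first kind costs at most $v_i$, and one of the second kind costs at most $2d_i+a_i^2v_i+(1-a_i)^2v_i^2/w_i=c_i$. \hfill$\square$

\section{The potential of a cluster}

This section shows that the equilibrium measure $e$ of a large cluster is close to $m/S$, and computes $S$. By Lemma \ref{basic}(i), $S(r')-S(r)\lesssim1+\log(r'/r)$ for $1\leq r\leq r'$.

Fix $\eps\in(0,1)$. We call a vertex $w$ \emph{poor} at range $r$ if $\chi(w)=1$ and
$$\sum_{|z-w|\leq r}G(z-w)m(z)<(1-\eps)S(r).$$

\begin{lemma}\label{poor}
If $r\geq2$ and $|w-y|>4r$, then
$$\nu[\bar m(y)\one_{\{w\text{ is poor}\}}]\leq C_\eps\,G(w-y)\,e^{-c_\eps S(r)}.$$
\end{lemma}

\begin{lemma}\label{energy}
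For every $y$, $\nu[m(0)m(y)\,Gm(y)]\leq G(y)(S(|y|)+C)$.
\end{lemma}

\begin{lemma}\label{asym}
We have $S(r)^2\sim2c_0\log r$ and $u(z)\lesssim\la z\ra^{-2}/S(|z|)$. If $F\geq0$ is continuous with compact support in $\R^6\setminus\{0\}$, then
\begin{equation}\label{gG}
\sum_wg(w)F(w/N)=\frac1{S(N)}\sum_wG(w)F(w/N)+o\Big(\frac{N^2}{S(N)}\Big).
\end{equation}
\end{lemma}

We first derive Lemma \ref{asym} from the two preceding lemmas. Let $A=B_{2N}\setminus B_N$. For $z\in A$, the variational formula for the capacity of $\C\cap A$ gives $h(z)\gtrsim N^{-4}(\sum_Am)^2/\sum_Am\,Gm$. By Cauchy--Schwarz and Lemma \ref{energy}, $u(z)\gtrsim N^{-2}/(S(2N)+C)$. Hence $S(2N)-S(N)\gtrsim1/(S(2N)+C)$, and $S$ tends to infinity.

Take $r=N/S(N)$, so that $S(r)\sim S(N)$. Since $Ge\leq1$, every $F\geq0$ on $\Z^6$ satisfies
$$\sum_{w\text{ not poor}}e(w)F(w)\leq\frac1{(1-\eps)S(r)}\sum_zm(z)\max_{|w-z|\leq r}F(w).$$
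Multiply by $m(0)$, integrate, and use Lemma \ref{poor}. As $\eps$ is arbitrary, we get the upper bound in (\ref{gG}). Next take $N=|z|$ and $F(w)=G(z-w)$ outside the two balls of radius $4r$ centred at $0$ and $z$. These balls contribute $O(r^2N^{-4})$ to $u(z)=Gg(z)$, so we obtain the bound on $u$.

For the lower bound in (\ref{gG}) we may assume that $F(\cdot/N)=\psi^2$, where $\psi\geq0$ is a fixed Lipschitz function of $w/N$. Write $S=S(N)$ and $Q=G(\psi^2)$ for $\sum G\psi^2$. The kernel $G$ is positive definite, and we apply this to $\psi(e-m/S)$. Using $2\psi(w)\psi(z)\leq\psi(w)^2+\psi(z)^2$ in the two square terms, we get
\begin{equation}\label{quad}
e(\psi^2)\geq\frac2S\sum_z\psi(z)m(z)\,G(\psi e)(z)-\frac1{S^2}\sum_z\psi(z)^2m(z)\,Gm(z).
\end{equation}
Against $m(0)\nu$, the last sum has integral at most $(S+C)Q$.

For $z\in\C$, $G(\psi e)(z)$ is the mean of $\psi$ at the last contact of a walk from $z$. Fix a small $\eta>0$, and let $\sigma$ be the time when this walk reaches distance $\eta N$ from $z$. Then $G(\psi e)(z)\geq\psi(z)-C\eta-CE_z[h(X_\sigma)]$. Lemma \ref{basic}(ii) and $u(x)=o(|x|^{-2})$ give $\nu[m(0)m(z)E_zh(X_\sigma)]=o(N^{-4})$ on the support of $\psi$. So the first sum in (\ref{quad}) has integral at least $Q-o(N^2)$, and (\ref{gG}) follows.

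Finally, $u=Gg$ and $g\lesssim G$ imply $S(N)=\sum_{w\in B_N}g(w)\,G*G(w)+O(1)$. Split this sum by a continuous dyadic partition of unity. By (\ref{gG}), the $k$-th piece is $s_k\sim c_0\log2/S(2^k)$, the unit sphere having area $\pi^3$. The partial sums $\Sigma_k$ of the $s_k$ satisfy $\Sigma_k\sim S(2^k)$, whence $\Sigma_k^2-\Sigma_{k-1}^2\to2c_0\log2$. This proves Lemma \ref{asym}.

\subsection{Proof of Lemma \ref{poor}}
Take $w=0$, and let $\sigma(r)$ be the exit time of $B_r$. Apply (\ref{dyn}) from a vertex within distance $1$ of $0$ to $y$, and use the Markov property at $\sigma(r)$. With $f=G\one_{B_r}$, we are left to prove
\begin{equation}\label{tail}
\PP(Y<(1-\eps)S(r))\leq C_\eps e^{-c_\eps S(r)},\qquad Y=\sum_\C m(f)\one_{H},
\end{equation}
where $H$ is the event that $\C$ has a contact in $[1,\sigma(r))$.

Given the walk, $Y$ is increasing in the soup. By (M), its conditional Laplace transform $\mathcal L$ satisfies $-\mathcal L'(t)\geq\nu[m(f)e^{-tm(f)}\one_H]\,\mathcal L(t)$. Therefore, as in Janson's inequality,
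\begin{equation}\label{janson}
\mathcal L(t)\leq\exp\big(-\nu[(1-e^{-tm(f)})\one_H]\big).
\end{equation}

Only scales larger than $|y|$ matter for a walk started at $y$. Precisely, if $0\leq F\lesssim G$,
\begin{equation}\label{scales}
\sum_zF(z)u(z-y)=\sum_{|z|>|y|}F(z)u(z)+O(1).
\end{equation}
Indeed the range $|z|\leq2|y|$ contributes $O(1)$ to both sides, and elsewhere $|u(z-y)-u(z)|\lesssim|y||z|^{-3}$.

Let $M$ be a large constant. Choose $3=r_0<\dots<r_J\leq r$ such that $M_j=S(r_{j+1})-S(r_j)$ lies in $[M,M+C]$ and $S(r)-S(r_J)\leq M+C$. Let $f_j$ be the restriction of $G$ to $B_{r_{j+1}}\setminus B_{r_j}$, and $f_{<j}=\sum_{i<j}f_i$. Let $H_j$ be the event of a contact in $[\sigma(r_j),\sigma(r_{j+1}))$. The $\nu$-integral in (\ref{janson}) is at least $\sum_jW_j$, where
$$W_j=\nu\big[(1-e^{-tm(f_j)})e^{-tm(f_{<j})}\one_{H_j}\big].$$
Condition on the walk up to its arrival at $y=X_{\sigma(r_j)}$. We have four estimates, in which the constants do not depend on $M$.
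\begin{itemize}
\item By (\ref{scales}) at $y$ and at $X_{\sigma(r_{j+1})}$, the mean of $\nu[m(f_j)\one_{H_j}]$ is at least $M_j-C$.
\item By (\ref{scales}) and Lemma \ref{basic}(iv), its second moment is $\lesssim M^2$.
\item We have $Gf_j(v)\lesssim\min(\la v\ra^{-2},r_{j+1}^2\la v\ra^{-4})$. So Lemma \ref{basic}(ii) and (\ref{scales}) give $\nu[m(f_j)^2h(y)]\lesssim\sum_vGf_j(v)^2u(v-y)\lesssim M$.
\item $\nu[m(f_j)m(f_{<j})]=f_j(Gf_{<j})\lesssim r_j^2\sum_{|z|>r_j}|z|^{-8}\lesssim1$.
\end{itemize}
Use $(1-e^{-a})e^{-b}\geq a-a^2/2-ab$ and $e^{-W}\leq1-W+W^2/2$. With $t=M^{-2}$, the conditional mean of $e^{-W_j}$ is at most
$$\exp(-tM_j+Ct+Ct^2M^2)\leq\exp(-t(1-C'/M)M_j).$$
Thus $\E e^{-tY}\leq C_M\exp(-t(1-C'/M)S(r))$. Taking $M>2C'/\eps$ gives (\ref{tail}).

\subsection{Proof of Lemma \ref{energy}}
Apply (\ref{dyn}) from $y$ to $0$, and let $T$ be the first contact. Bounding $m'(z)$ by $|\phi_z|$ plus the contribution of the local time, we get
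$$\nu[m(0)m(y)m(z)]\leq\nu\big[m(z)E_y[G(X_T);T<\infty]\big]+CG(y-z)G(z).$$
We sum this against $G(y-z)$. The last term gives $O(G(y))$. Note also that $\nu[m(z)P_y(X_T=w)]\lesssim G(y-w)G(w-z)$. The range $|z-y|>|y|$ therefore gives at most
$$C\la y\ra^{-2}\sum_wG(y-w)G(w)\lesssim G(y).$$
For $|z-y|\leq|y|$, write $G(X_T)\leq G(y)+(G(X_T)-G(y))_+$. The first part gives exactly $G(y)S(|y|)$. The second gives at most $C\sum_w\la w-y\ra^{-6}(G(w)-G(y))_+$. Bound the positive part by $C|w-y|\la y\ra^{-5}$ when $|w-y|\leq|y|/2$, and by $G(w)$ otherwise. The sum is then $O(G(y))$.

\section{Double contacts}

To a large time scale $n$ we associate
$$\ell=(\log n)^{20},\qquad D=n/\ell,\qquad\delta=\lfloor n/\ell^2\rfloor,\qquad r=\sqrt n/\ell^2,\qquad S=S(r).$$
By Lemma \ref{asym}, $S^2\sim c_0\log n$. If $\chi(x)=1$, let $\hat x$ be the lexicographically first vertex of $\C$ within distance $1$ of $x$.

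A \emph{bubble} of the two-sided walk is a triple $(\C,s,t)$, where $s<t$ are contacts of $\C$ and there is none in $[s-\delta,s)\cup(t,t+\delta]$. Its \emph{span} is $\tau=t-s$ and its \emph{chord} is $R_\C(\hat X_s,\hat X_t)$. It is \emph{maximal} if $s$ and $t$ are the first and last contacts in $\Z$. It is \emph{clean} if the following two conditions hold:
\begin{itemize}
\item there is no contact in $(s+\delta,t-\delta)$;
\item every vertex of $\C$ within Euclidean distance $1$ of some $X_j$, $s\leq j\leq s+\delta$, is within $d_\C$-distance $D$ of $\hat X_s$, and symmetrically at $t$.
\end{itemize}

For given $s$ and $\tau$, the expected sum over bubbles of a translation invariant functional $\Psi(\C,X_s,X_t)$ equals
\begin{equation}\label{exact}
\nu\Big[e^\delta(0)\sum_yp_\tau(y)e^\delta(y)\Psi(\C,0,y)\Big].
\end{equation}
For maximal bubbles, $e^\delta$ is replaced by $e$. We also need a rough bound. Given the walk, the mean number of clusters with contacts at $s$ and $t$ is $\lesssim G(X_t-X_s)$. By H\"older's inequality, for any event $\mathcal B$ depending on the walk,
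\begin{equation}\label{rough}
\E\big[\one_{\mathcal B}\,\#\{\C:\ s,t\text{ are contacts}\}\big]\lesssim(1+\tau)^{-2}\PP(\mathcal B)^{1/4}.
\end{equation}

The following property will be established in Section 5.
\begin{enumerate}
\item[(H)] As $n\to\infty$, $\ell\rho(n)\to\infty$, and $R(0,k)/(k\rho(n))\to1$ in probability, uniformly for $k/n$ in compact subsets of $(0,\infty)$.
\end{enumerate}

\begin{lemma}\label{bubble}
Fix a compact interval $J\subset(0,\infty)$. Consider the bubbles with $s=0$ and $\tau/n\in J$. Let $\mu_n$ be $n\log n$ times the intensity measure of the points $(\tau/n,\text{chord}/(n\rho(n)))$, and define $\mu_n'$ likewise for maximal bubbles. Let $\mu=(\tau+\tau')^{-3}d\tau\,d\tau'$ on $J\times\R_+$.
\begin{enumerate}
\item[\rm(i)] The total masses of $\mu_n$ and $\mu_n'$ converge to that of $\mu$, and the bubbles that are not clean contribute $o(1)$.
\item[\rm(ii)] If {\rm(H)} holds, then $\mu_n$ and $\mu_n'$ converge weakly to $\mu$.
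\end{enumerate}
\end{lemma}

\begin{lemma}\label{quenched}
Given the walk, let $\Lambda_n$ be the $\nu$-mass of the clusters having two contacts in $[-4n,4n]$ at least $n$ apart. Then $\PP(\Lambda_n>(\log n)^{-1/4})\lesssim1/\ell$.
\end{lemma}

\subsection{Proof of Lemma \ref{bubble}}

\subsubsection{Upper bound}
Call $z\in\C$ \emph{admissible} for $x$ if $|z-x|\leq r$ and $d_\C(\hat x,z)\leq D$. Let $\kappa$ be symmetric with $0\leq\kappa(y)\lesssim n^{-2}e^{-c|y|^2/n}$, and put $\kappa^*(y)=\max_{|y'-y|\leq2r}\kappa(y')$. Let $\Psi,\Psi'$ be translation invariant with values in $[0,1]$, and suppose that $\Psi(\C,x,y)\leq\Psi'(\C,z,z')$ whenever $z$ is admissible for $x$ and $z'$ for $y$. We claim that
\begin{multline}\label{transport}
\nu\Big[e^\delta(0)\sum_y\kappa(y)e^\delta(y)\Psi(\C,0,y)\Big]\\
\leq\frac1{S^2}\,\nu\Big[m(0)\sum_z\kappa^*(z)m(z)\Psi'(\C,0,z)\Big]+o\Big(\frac1{n\log n}\Big).
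\end{multline}

Call $x$ \emph{regular} if $\sum G(z-x)m(z)\geq(1-2\eps)S$, the sum being over admissible $z$. If $\chi(x)=1$ and $x$ is not regular, then either $x$ is poor, or the inadmissible $z$ with $|z-x|\leq r$ contribute at least $\eps S\geq1$. Note that $\|G\kappa\|_\infty\lesssim1/n$. By Lemma \ref{poor} and Lemma \ref{basic}(iii), the pairs in which one point is not regular contribute to the left side of (\ref{transport}) at most
$$C_\eps n^{-1}\big(e^{-c_\eps S}+r^2/n+r^2/D\big)=o(1/(n\log n)).$$
Since $\delta/r^2\to\infty$, we have $G_\delta\sim G$ uniformly on $B_r$. So for regular $x$,
$$e^\delta(x)\leq\frac{1+o(1)}{(1-2\eps)S}\sum_{z\text{ admissible}}e^\delta(x)G_\delta(x-z)m(z).$$
Insert this at both points in (\ref{mtp}), and sum over these points using $G_\delta e^\delta\leq1$. Letting $\eps\to0$ proves (\ref{transport}).

Now take $\kappa=\sum_{\tau/n\in J}p_\tau$. By the local limit theorem, $n^2\kappa(\sqrt n\,\cdot)$ converges uniformly to a continuous function. Hence $\sum(\kappa^*-\kappa)G=o(1/n)$, and
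\begin{equation}\label{total}
\sum_y\kappa(y)G(y)=\sum_{\tau/n\in J}\sum_{k\geq0}p_{\tau+k}(0)\sim\frac{c_0}n\,\mu(J\times\R_+).
\end{equation}
With $\Psi=\Psi'=1$, (\ref{exact}) and (\ref{transport}) bound the total mass of $\mu_n$ by $\mu(J\times\R_+)+o(1)$.

Assume (H), and let $F:\R_+\to[0,1]$ be Lipschitz. Moving to admissible points changes the chord by at most $2D=o(n\rho(n))$. So (\ref{transport}) and (\ref{dyn}) give
$$\mu_n(1\otimes F)\leq\frac{n}{c_0}\sum_k\E\Big[\kappa(X_k)F\Big(\frac{R(0,k)}{n\rho(n)}\Big)\Big]+o(1).$$
We have $\kappa\lesssim n^{-2}$ and $\E\kappa(X_k)\lesssim n(n+k)^{-3}$. Thus (H) allows us to replace the argument of $F$ by $k/n$, and
\begin{equation}\label{limsup}
\limsup\mu_n(1\otimes F)\leq\mu(1\otimes F).
\end{equation}

\subsubsection{Lower bound}
Shorten the range of $\tau$, if necessary, so that it starts with an even integer and ends with an odd one. Then $\kappa$ is a sum of kernels $p_{2j}+p_{2j+1}$, so it is positive semidefinite. Apply this to $e-m/S$ in (\ref{mtp}):
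$$\nu\Big[e(0)\sum_y\kappa(y)e(y)\Big]\geq\frac2S\sum\kappa g-\frac1{S^2}\sum\kappa G\geq\frac{1-o(1)}{S^2}\sum\kappa G,$$
by (\ref{gG}). In view of (\ref{total}) and $\mu_n'\leq\mu_n$, both total masses converge. Under (H), we apply (\ref{limsup}) to $F$ and $1-F$, and to all subintervals of $J$. This proves (ii).

\subsubsection{Clean bubbles}
For the second condition in the definition, sum over $j\leq\delta$ and over the position of $X_j$, and apply Lemma \ref{basic}(iii) with the endpoint $X_\tau$ as third point. The failures have intensity $\lesssim\delta/(Dn)\leq1/(\ell n)$.

For the first condition it is enough, by time reversal, to consider contacts in $(\delta,\tau/2]$. Let $\Phi_j(x)=\sum_wp_j(w-x)h(w)$ be the probability, from $x$, of a contact at some time $\geq j$. The probability of a contact in $(\delta,\tau/2]$ together with $X_\tau=y$ is
$$\lesssim\min\big(n^{-3}\Phi_\delta(0),\,p_\tau(y)\big)\lesssim n^{-3}e^{-c|y|^2/n}\,\Phi_\delta(0)^{1/2}.$$
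If $|z-x|\leq r$, coupling two walks gives $\Phi_\delta(x)\leq\Phi_{\delta-1}(z)+C/\ell$. We may therefore use (\ref{transport}) with $\kappa(y)=n^{-2}e^{-c|y|^2/n}$. By Lemma \ref{basic}(ii) and Lemma \ref{asym},
$$\nu[m(0)m(\kappa^*)\Phi_{\delta-1}(0)]\lesssim\frac1{nS}\sum_v\frac{G(v)\min(1,n^2\la v\ra^{-4})}{|v|^2+\delta}\lesssim\frac{\log\ell}{nS}.$$
By Cauchy--Schwarz, the failures have intensity $o(1/(nS^2))$. The proof of the lemma is complete.

\subsection{Proof of Lemma \ref{quenched}}
It suffices to bound the mass of the clusters with contacts in both $I$ and $I'$, for $O(1)$ pairs of intervals of length at most $n$, with $I'$ beginning at least $n/2$ after the end of $I$. Let $b=\sqrt n/\ell$ and
$$M=\sup_y\sum_{j\in I}(|X_j-y|+b)^{-2}.$$
For fixed $y$, this sum has mean $\lesssim\log\ell$ from every starting point, hence an exponential tail on that scale. It changes by a bounded factor when $y$ moves by $b$, and it is $O(1)$ when $y$ is at distance $\sqrt n$ or more from $X(I)$. A union bound over $O(\ell^{12})$ points gives $M\lesssim(\log\ell)^2$ with probability $1-O(1/\ell)$.

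With the same probability, $X(I)$ and $X(I')$ are at distance more than $b$. To see this, sample the walk at time spacing $b^2\ell^{-1/4}$. It moves by more than $b$ between two samples with probability $O(e^{-c\ell^{1/4}})$, and the expected number of sampled pairs within distance $3b$ is $\lesssim\ell^{9/2}\ell^{-6}$.

Condition on the walk up to the beginning of $I'$. Apply Lemma \ref{basic}(iv) to the restriction of $\nu$ to clusters with a contact in $I$, and to the set of points at distance more than $b$ from $X(I)$. By Lemma \ref{basic}(i) and Lemma \ref{asym}, the supremum there is $\lesssim M/S$. Hence the mass in question is $\lesssim(\log\ell)^3/S$ with probability $1-O(1/\ell)$.

\section{Distance and resistance}

The main estimate concerns a single long piece of the walk.

\begin{lemma}\label{rho}
We have $\rho(n)=(\log n)^{-\alpha+o(1)}$, and {\rm(H)} holds. With probability tending to one, $R(j,k)\leq(k-j)\rho(n)+o(n\rho(n))$ for all $0\leq j\leq k\leq n$.
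\end{lemma}

Before proving it, we deduce Theorem \ref{main}. Write $K_n=K_{[0,n]}$, $K=K_{[0,\infty)}$, $\lambda=\log\log n$ and $v_n=n^2(\log n)^{-1/2}$. By Lemma \ref{asym},
\begin{equation}\label{vol}
\E|K\cap B_r|\lesssim\sum_{z\in B_r}u(z)\lesssim r^4(\log r)^{-1/2}.
\end{equation}
We claim that, with probability tending to one,
\begin{align}
&K_n\cap\Z^6\subset B_{\lambda^4\sqrt n},\label{c1}\\
&\#\{z\in K:R_K(0,z)\leq3n\rho(n)\}\geq\lambda^{-5}v_n,\label{c2}\\
&R_K(0,K\setminus K_n)\geq n\rho(n)/3.\label{c3}
\end{align}

Let $\mathcal E$ be a set of clusters, and let $Z(\C)$ be a set of vertices of $\C$. The variables $m'(0)$ and $m'(X_k)$ in (\ref{dyn}) exceed $\lambda$ with probability $o(1)$. Hence
$$\sum_{k=n}^{2n}\PP\big(K_k\in\mathcal E,\ X_k\in Z(K_k),\ |Z(K_k)|\leq v\big)\leq\lambda^2v\,\PP(\C_0\in\mathcal E,\ Z(\C_0)\neq\emptyset)+o(n).$$
For (\ref{c1}), take $Z=\C\cap B_{\lambda\sqrt n}$ and $v=\lambda^5v_n$, and let $\mathcal E$ be the clusters with a vertex outside $B_{\lambda^4\sqrt n}$. The conditions on $Z$ hold with high probability by (\ref{vol}), and the right side is $o(n)$ by (\ref{arm}). For (\ref{c2}), let $\mathcal E$ be all clusters, $v=\lambda^{-5}v_n$ and
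$$Z=\{z\in\C:|z|>\sqrt n/\lambda,\ R_\C(0,z)\leq3n\rho(n)\}.$$
Then $X_k\in Z(K_k)$ with high probability by (H), and the right side is again $o(n)$.

For (\ref{c3}), let $V$ be the potential of $K_n$ between $0$ and $X_n$. By Lemma \ref{rho}, with high probability $V(X_j)\geq(\frac12-o(1))n\rho(n)$ for all $j\in[n/2,n]$. The probability that $X[0,n/2]$ is adjacent to $X[n,\infty)$, or that some cluster has contacts in both time intervals, is $\lesssim\sum_{j\leq n/2}\E u(X_n-X_j)\to0$. Otherwise $\min(V,n\rho(n)/3)$ extends by a constant to $K\setminus K_n$ with no increase in energy or Lipschitz constant. This gives (\ref{c3}).

Parts (i) and (ii) now follow. For the distance and resistance to $K\setminus B_r$, take $n=\lambda r^2$ in (H) for the upper bounds, and $n=\lambda^{-9}r^2$ in (\ref{c1}) and (\ref{c3}) for the lower bounds (with $\lambda=\log\log r$ here). Moreover $|K_n|\leq\lambda^{17}v_n$ with high probability, by (\ref{vol}) and (\ref{c1}). Together with (\ref{c2}) and (\ref{c3}), this shows that the $R$-ball of radius $r$ has volume $\approx r^2(\log r)^{2\alpha-1/2}$.

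For (iii), let $R$ be the resistance and $R_*=R_K(0,K\setminus B_r)$. The Green function $\mathsf g$ killed outside $B_r$ satisfies $R_*-R_K(0,z)\leq\mathsf g(0,z)\leq R_*$. Summing over $z$, and using (\ref{vol}) and the volume of the ball of radius $R_*/2$, we get $\mathcal T_r\approx r^6(\log r)^{-5/6}$. Next,
$$Q(t):=\int_0^\infty e^{-s/t}q_s\,ds\asymp\sup_{f(0)=1}\Big(\sum_{\text{edges}}|\nabla f|^2+t^{-1}\sum f^2\Big)^{-1}.$$
The function used for (\ref{c3}) gives $Q(t)\gtrsim\min(n\rho(n),t/|K_n|)$. Conversely, any $f$ with $f(0)=1$ either exceeds $1/2$ on the whole ball in (\ref{c2}), or has energy $\gtrsim1/(n\rho(n))$. So $Q(t)\lesssim n\rho(n)+\lambda^5t/v_n$. Choosing $n$ with $t\sim n^3(\log n)^{-5/6}$ yields $Q(t)\approx t^{1/3}(\log t)^{-1/18}$. Since $q_t$ is decreasing, $q_t\lesssim Q(t)/t$, and $Q(t')\leq eQ(t)+t'q_t$ for $t'\geq t$. Taking $t'=t(\log t)^\eps$ with $\eps$ arbitrarily small gives the matching lower bound. This proves the theorem.

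\subsection{Two preliminary estimates}

\subsubsection{Sums over blocks}
Put $R_j=R(jT,(j+1)T)$. Suppose $\sqrt n\leq T\leq n/\ell^{12}$. We show that, with probability $1-O(1/\ell)$, for all intervals $I\subset[-4n,4n]$,
\begin{equation}\label{blocks}
\sum_{j:\,[jT,(j+1)T]\subset I}R_j=\rho(T)|I|+O(n/\ell^2).
\end{equation}
On this event, subadditivity gives
\begin{equation}\label{upper}
R(j,k)\leq\rho(T)(k-j)+Cn/\ell^2,\qquad-4n\leq j\leq k\leq4n.
\end{equation}

For $2\leq j\leq8T$, let $a=\sqrt T\,j^{1/3}$. Recompute $R_0$ and $R_j$ using only the loops within distance $a$ of $X_0$ and of $X_{jT}$, respectively. By (\ref{arm}), the values change with probability $\lesssim e^{-cj^{2/3}}+T\theta(a/4)\lesssim(\log T)^{1/2}j^{-2/3}$. Given the walk, the new values are independent unless $|X_{jT}-X_0|\leq3a$, an event of probability $O(1/j)$. Their conditional means depend on disjoint increments of the walk. Thus $|{\rm Cov}(R_0,R_j)|\lesssim T^2(\log T)^{1/2}j^{-2/3}$.

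By Chebyshev's inequality, a given partial sum deviates from its mean by $n/\ell^2$ with probability $\lesssim\ell^4(n/T)^{-2/3}(\log n)^{1/2}$. The partial sums are monotone, so it is enough to check $O(\ell^2)$ of them. This proves (\ref{blocks}).

\subsubsection{Cut times}
We next show that
\begin{equation}\label{apriori}
\rho(n)\gtrsim(\log n)^{-3/2}.
\end{equation}
Let $\epsilon_\C(w)$ be the probability that a walk from $w$ has no contact with $\C$ at times $\geq1$. It is decreasing in $\C$, and $e(w)\leq\chi(w)\epsilon_\C(w)$. For $4n<|w|\leq8n$, formula (\ref{dyn}) and the Markov property at time $n$ give
$$g(w)\lesssim n^{-4}\max_{|w'-w|\leq1}\E_{w'}[\epsilon_{K_{[1,n]}}(w)].$$
By (\ref{gG}), the maximum is $\gtrsim(\log n)^{-1/2}$. Joining the two walks, we find that $K_{[-n,0]}$ and $K_{[3,n]}$ are disjoint with probability $\gtrsim(\log n)^{-1/2}$.

If $K_{[0,j]}$ and $K_{[j+3,n]}$ are disjoint, the edges within bounded distance of $X_j$ separate $X_0$ from $X_n$ in $K_{[0,n]}$. Outside an event of probability $O(1/n)$, no site is visited more than $C\log n$ times, so each edge lies in $O(\log n)$ of these cutsets. The Nash-Williams inequality, and its obvious analogue for the distance, give (\ref{apriori}).

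\subsection{Proof of Lemma \ref{rho}}

\subsubsection{Slow variation}
Let $\sqrt n\leq T\leq n/\ell^{12}$, and consider
$$H_n=R(-n,0)+R(0,n)-R(-n,n)\in[0,2n],\qquad\E H_n=2n(\rho(n)-\rho(2n)).$$
Glue disjoint copies of $K_{[-n,0]}$ and $K_{[0,n]}$ at $X_0$, and let $V$ be the potential of this network between $X_{-n}$ and $X_n$.

Call a cluster \emph{shared} if it has contacts in both $[-n,0]$ and $[0,n]$. In each half, its \emph{ports} are those of its vertices that lie on the walk or on an edge not contained in the cluster. A port is equal or adjacent to $X_j$ for some contact $j$. The graph $K_{[-n,n]}$ is obtained by merging the two copies of each shared cluster, and by adding some edges $\{X_s,X_t\}$ with $s\leq0\leq t$.

Instead, attach a third copy of each shared cluster along its ports, and short-circuit all adjacent pairs $X_s,X_t$ with $s\leq0\leq t$. A function on this network defines one on $K_{[-n,n]}$, by using the third copies, with no larger energy or Lipschitz constant. So Lemma \ref{collapse} bounds $H_n$. The short circuits cost $O(\log n)$ in expectation.

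Let $s\leq0\leq t$ be the first and last contacts of a shared cluster in $[-n,n]$, and let $\tau=t-s$. Its cost is at most $\tau+2$. By (\ref{rough}), the clusters with $\tau\leq n/\ell$ cost $O(n/\ell)$ in expectation. The same holds for those with $s$ or $t$ within $Cn/\ell^2$ of $\pm n$. The failure of (\ref{upper}) also contributes $O(n/\ell)$ to $\E H_n$.

Every other shared cluster forms a bubble at a dyadic scale $n'\asymp\tau$. On the event (\ref{upper}), $V$ oscillates on its ports by at most
\begin{equation}\label{osc}
\rho(T)\tau+Cn/\ell^2=(1+o(1))\rho(T)\tau,
\end{equation}
where we used (\ref{apriori}). By Lemma \ref{bubble}(i), the scale $n'$ contributes $O(\rho(T)n'/\log n)$ to $\E H_n$. Summing over $n'$, we obtain
\begin{equation}\label{crude}
0\leq\rho(n)-\rho(2n)\lesssim\rho(T)/\log n.
\end{equation}

Put $\rho_j=\rho(2^j)$ and $w=\lceil K\log j\rceil$, with $K$ a large constant. For $j-4w\leq i\leq j$, (\ref{crude}) gives $\rho_{i-w}-\rho_i\lesssim(w/j)\rho_{i-2w}$. So for large $j$, $\rho_{i-w}\geq(1+\eps)\rho_i$ implies $\rho_{i-2w}\geq\sqrt j\,\rho_{i-w}$. If this happened at $i=j$, four iterations would give $\rho_{j-5w}\geq j^2\rho_j>1$, which is absurd. Hence $\rho_{j-w}/\rho_j\to1$. Subadditivity gives $\rho(k')\leq\rho(k)+k/k'$ for $k\leq k'$. It follows that $\rho(k)\sim\rho(n)$, uniformly when $|\log(k/n)|=O(\log\log n)$.

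Take $T=\lfloor n/\ell^{12}\rfloor$, so that $\rho(T)\sim\rho(n)$. Then (\ref{upper}) is the last assertion of the lemma. For $k\asymp n$, it also shows that the positive part of $R(0,k)/(k\rho(n))-1$ tends to $0$ in $L^1$. The mean of this variable tends to $0$, and (H) follows. Finally, (\ref{crude}) becomes
\begin{equation}\label{slow}
\rho(2n)\geq(1-C/\log n)\rho(n).
\end{equation}

\subsubsection{Lower bound}
We return to the estimate of $H_n$, with $\rho(T)\sim\rho(n)$. The spans $\tau\leq\eta n$ contribute $O(\eta\,n\rho(n)/\log n)$. By Lemma \ref{bubble}(i), the bubbles with $\tau>\eta n$ that are not clean contribute $o(n\rho(n)/\log n)$.

The ports of a clean bubble form two sets $A$ and $A'$, corresponding to contacts near $s$ and near $t$. On each of them $V$ oscillates by at most $\delta+2$, and each lies within $d_\C$-distance $D$ of $\hat X_s$ or $\hat X_t$. If $w$ is the chord, Lemma \ref{collapse} applied inside $\C$ gives $R_\C(A,A')\geq w-4D$. By (\ref{osc}), the bubble therefore costs at most $\Delta(\rho(n)\tau,w)+o(n\rho(n))$.

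A given span allows $\min(\tau,2n-\tau)+1$ values of $s$. We apply Lemma \ref{bubble}(ii) and let $\eta\to0$. By (\ref{integrals}) and homogeneity,
\begin{equation}\label{alpha}
\int_0^\infty\Delta(\tau,\tau')(\tau+\tau')^{-3}d\tau'=\alpha/\tau.
\end{equation}
Hence
$$\E H_n\leq\frac{n\rho(n)}{\log n}\Big(\alpha\int_0^2\min(\tau,2-\tau)\frac{d\tau}\tau+o(1)\Big)=\frac{n\rho(n)}{\log n}\big(2\alpha\log2+o(1)\big).$$
Thus $\rho_{j+1}\geq\rho_j(1-(\alpha+o(1))/j)$, and $\rho(n)\geq(\log n)^{-\alpha-o(1)}$.

\subsubsection{Upper bound}
Let $T$ be a large power of $2$, and let $N=LT$ with $L=2^{\lfloor(\log T)^{1/10}\rfloor}$. Let $\ell$ correspond to $T$. We compare $R(0,N)$ with $\sum_{j<L}R_j$, whose mean is $N\rho(T)$.

Let $n$ range over the powers of $2$ in $[T\ell^{13},N/\ell]$. There are $(1+o(1))\log_2L$ of them, and $\rho(n)\sim\rho(T)$ uniformly, by (\ref{slow}). The \emph{candidates} at scale $n$ are the clean maximal bubbles with $[s,t]\subset[0,N]$ and $\tau\in[n,2n)$. The \emph{gain} of a candidate with chord $w$ is $\Delta(\rho(T)\tau,w)$. By Lemma \ref{bubble} and (\ref{alpha}), the expected total gain of the candidates at all scales is
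\begin{equation}\label{gain}
(\alpha+o(1))\,N\rho(T)\frac{\log L}{\log T}.
\end{equation}

Discard each candidate whose time interval meets that of another candidate with at least as large a span. Suppose $(\C,s,t)$ is discarded. Then, at one of our scales $n'\geq n$, another cluster has two contacts at least $n'$ apart in $[s-4n',s+4n']$. Given the walk and $\C$, (M) bounds the probability of this by $\sum_{n'}\Lambda_{n'}$, computed for the walk shifted by $s$. By Lemma \ref{quenched}, this sum is $O((\log T)^{-1/4}\log L)=o(1)$, outside an event of probability $O(\ell^{-1}\log L)$ that depends only on the walk. On the good event we use Lemma \ref{bubble}(i), and on its complement we use (\ref{rough}). The expected gain of the discarded candidates is thus at most
$$CN\rho(T)\log L\,\Big(\frac{o(1)}{\log T}+(\ell^{-1}\log L)^{1/4}\Big),$$
which is negligible compared with (\ref{gain}).

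The remaining candidates have disjoint time intervals. Consider one of them, at scale $n$. Let $[s',t']$ be the union of the blocks contained in $(s+\delta,t-\delta)$, and let $\Sigma$ be the sum of the corresponding $R_j$. The network $K_{[s',t']}$ is disjoint from $\C$, and $R(s',t')\leq\Sigma$. A second route from $X_{s'}$ to $X_{t'}$ goes through $\C$ from $\hat X_s$ to $\hat X_t$, with $O(D)$ further edges. For the distance, take the shorter route. For the resistance, divide a unit flow between the two, and handle the further edges by the triangle inequality in $\ell^2$. In both cases
$$R_{K_{[0,N]}}(X_{s'},X_{t'})\leq\Sigma-\Delta(\Sigma,w)+O(n/\sqrt\ell).$$

Cover $[0,N]$ by $O(N/n)$ translates of $[-4n,4n]$, so that each candidate at scale $n$ lies in one of them. Where (\ref{blocks}) holds, we may replace $\Delta(\Sigma,w)$ by the gain, with the same error. We drop the candidates in the windows where it fails. As their intervals are disjoint, this loses $O(N/\ell)$ per scale in expectation. All the errors add up to $O(N\log L/\sqrt\ell)$, which is negligible compared with (\ref{gain}) by (\ref{apriori}).

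The triangle inequality for $R$ in $K_{[0,N]}$ now gives
$$\rho(LT)\leq\rho(T)\Big(1-(\alpha-o(1))\frac{\log L}{\log T}\Big).$$
Iterating, and using monotonicity along the powers of $2$, we get $\rho(n)\leq(\log n)^{-\alpha+o(1)}$. Lemma \ref{rho} is proved. \hfill$\square$

\end{document}
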